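\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\out}{\textup{Out}(F_r)}
\newcommand{\G}{\Gamma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mG}{\mathcal G}
\newcommand{\mP}{\mathcal P}
\newcommand{\mF}{\mathcal F}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Minimal stretch factors in $\mathrm{Out}(F_r)$ for every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r$ we determine the least stretch factor of a fully irreducible element of $\out$. Its $r$th power tends to $2$. We also determine the least stretch factor of an arbitrary exponentially growing element of $\out$.
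\end{abstract}

\section{Introduction}

The \emph{stretch factor} of an outer automorphism $\vphi$ of the free group $F_r$ is
\[\la(\vphi)=\sup_{w\in F_r}\limsup_{n\to\infty}|\vphi^n(w)|^{1/n},\]
where $|\cdot|$ is cyclically reduced length. Let $\la_r$ be its least value on the fully irreducible elements of $\out$.

Andrew, Hillen, Lyman, and Pfaff \cite{AHLP} proved that $\la_3$ is the real root $\theta\approx1.1673$ of $x^5-x-1$. It is attained by
\[\psi\colon\quad x\mapsto y,\quad y\mapsto z,\quad z\mapsto zx^{-1}.\]
Their proof uses tables of Perron numbers of low degree. We solve the problem in all ranks.

\begin{thmx}\label{t:minimal}
For each $r\geq2$, the number $\la_r$ is the largest real root of the following polynomial:
\[
\begin{array}{ll}
x^{r+2}-x-1 & \text{if } r\equiv0 \pmod 3,\\
x^{r+2}-x^2-1 & \text{if } r\equiv5 \pmod 6,\\
x^7-x^2-x-1 & \text{if } r=4\quad(\la_4\approx1.2032),\\
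x^{15}-x^8-x^3-1\quad & \text{if } r=7\quad(\la_7\approx1.1074),\\
x^{16}-x^5-x-1 & \text{if } r=8\quad(\la_8\approx1.0828),\\
x^r-x-1 & \text{otherwise.}
\end{array}
\]
In particular, $\la_r^{\,r}\to2$. The minimum is the same over all irreducible elements of infinite order. In the first five cases, exactly one conjugacy class of such elements attains it.
\end{thmx}

For general $r$, Algom-Kfir and Rafi \cite{AKR} gave bounds that place the limit points of $\la_r^{\,r}$ above $3^{1/3}$. They also constructed train track maps, on roses and on triangles with multiple edges, for which $\la^r\to2$. They conjectured that the triangle maps, which exist when $r\not\equiv1\pmod3$, are minimizers. Theorem~\ref{t:minimal} confirms this for $r\equiv0\pmod3$ and $r\equiv5\pmod6$. For $r\equiv2\pmod6$ the smallest triangle map represents a reducible element. Hillen \cite{Hil} bounded the stretch factor from below in terms of the numbers of folds and edges, classified the graphs carrying irreducible single-fold maps, and proved the last two assertions of Theorem~\ref{t:minimal} for $r=3$. For closed surfaces, the analogue of $\la_r^{\,r}\to2$ is the golden ratio conjecture; see \cite{Hir}.

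The lower bound in Theorem~\ref{t:minimal} comes from a classification. The maps named in it are defined in \S\ref{s:maps}.

\begin{thmx}\label{t:class}
Let $r\geq4$, and suppose $\vphi\in\out$ has an expanding irreducible train track representative whose stretch factor satisfies $\la^r\leq\la+1$. Then, for a suitable marking, $\vphi$ is represented by a rose map, by a triangle map $T_{r,j}$ with $j\in\{1,2,4\}$, or by one of $E_4,E_5,E_7,E_8,E_{11}$. Moreover, $\la$ is the Perron--Frobenius eigenvalue of that map.
\end{thmx}

We can also drop the irreducibility hypothesis. The minimum is then governed by $\psi$.

\begin{thmx}\label{t:all}
The least stretch factor greater than $1$ of any element of $\out$ is $\la_r$ for $r\in\{2,5\}$, and is $\theta^{1/\lfloor r/3\rfloor}$ for all other $r\geq3$.
\end{thmx}

To prove Theorem~\ref{t:class}, we show that a small stretch factor forces the fundamental groupoid on the periodic vertices to have a basis consisting of consecutive iterates of one path. The relation expressing the next iterate must close up at the vertices. The resulting congruences spread out its letters, and this bounds $\la$ from below.

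Three ingredients have precedents. Grouping edges into ``stacks'' of iterates is an idea of \cite{AKR}, developed in \cite{Hil}. Lemma~\ref{l:digraph} is modeled on McMullen's classification of the graphs with growth rate less than $8$ \cite{McM}, although we prove it directly. Lemma~\ref{l:onerel} is a groupoid form of the one-relator argument of Magnus, Moldavanskii, and Brown; see \cite{Bro}.

\subsection*{Structure of the paper}
After the background in \S\ref{s:background}, we describe the minimizers in \S\ref{s:maps}. The basis of iterates is constructed in \S\ref{s:stacks}. Theorems~\ref{t:class}, \ref{t:minimal}, and~\ref{t:all} are proved in \S\ref{s:class}, \S\ref{s:minimal}, and \S\ref{s:all}, respectively.

\section{Background}\label{s:background}

\subsection{Train track maps}
Graphs are finite and connected, and a bar denotes reversal. A \emph{train track (tt) map} is a homotopy equivalence $f\colon\G\to\G$ that sends vertices to vertices and all of whose positive powers immerse each edge. We require every vertex of $\G$ to have valence at least $3$. If $\G$ has rank $r$, it then has at most $2r-2$ vertices and at most $3r-3$ edges.

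The \emph{transition digraph} of $f$ has a node for each edge of $\G$, and an arc from $e$ to $e'$ for each time $f(e)$ crosses $e'$ in either direction. The map is \emph{irreducible} if this digraph is strongly connected. In that case $\G$ has edge lengths $\ell$ with $\ell(f(e))=\la\,\ell(e)$, where $\la$ is the Perron--Frobenius (PF) eigenvalue of the digraph. This $\la$ is the stretch factor of the outer automorphism that $f$ represents. We call $f$ \emph{expanding} if $\la>1$.

An element of $\out$ is \emph{irreducible} if it preserves no nonempty proper free factor system, and \emph{fully irreducible} if all its positive powers are irreducible. Every irreducible element of infinite order has an expanding irreducible tt representative \cite{BH}.

\subsection{Whitehead graphs \& full irreducibility}
A \emph{direction} is an oriented edge, regarded as based at its initial vertex, and $Df(e)$ is the first edge of $f(e)$. A \emph{turn} is a pair of directions at one vertex. It is \emph{legal} if no power of $Df$ identifies its two directions. A path containing $ee'$ \emph{takes} the turn $\{\bar e,e'\}$. The \emph{local Whitehead graph} at a vertex joins two directions there when some $f^n(e)$ takes the turn they form.

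\begin{prop}[{\cite[Theorem 1.2]{Kap}}]\label{p:FIC}
Suppose $\vphi$ has an expanding irreducible tt representative whose local Whitehead graphs are all connected. If no positive power of $\vphi$ fixes the conjugacy class of a primitive element, then $\vphi$ is fully irreducible.
\end{prop}

Primitive elements are nonzero in homology. So the last hypothesis holds if no eigenvalue of $\vphi$ on $H_1(F_r)$ is a root of unity.

\section{The one-stack maps}\label{s:maps}

A \emph{one-stack map} is a self-map of a graph with edges $a_0,\dots,a_{d-1}$ of the form
\[a_0\mapsto a_1\mapsto\dots\mapsto a_{d-1}\mapsto w,\]
which permutes the vertices and for which the path $w$ crosses $a_0$ exactly once. It is a homotopy equivalence with strongly connected transition digraph. If the letters of $w$ have indices $j_1,\dots,j_k$, its PF eigenvalue is the unique positive solution of
\begin{equation}\label{e:PF}
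\la^d=\la^{j_1}+\dots+\la^{j_k}.
\end{equation}
We need the following examples. In each, the first subscript is the rank.
\begin{itemize}
\item A \emph{rose map} has one vertex and $d=r$, and $w$ is a product of $a_0^{\pm1}$ and $a_1^{\pm1}$ in either order. We write $R_r$ for the one with $w=a_0a_1$.
\item The \emph{triangle map} $T_{r,j}$ has $d=r+2$, and is defined when $0<j<d$, $3\nmid j$, and $3\mid d+j$. Its vertex set is $\ZZ/3$, the edge $a_i$ runs from $i$ to $i+j$, and $w=\bar a_j\bar a_0$.
\item The map $E_4$ has $d=7$ and vertex set $\ZZ/4$. The edge $a_i$ runs from $i$ to $i+1$, and $w=\bar a_2\bar a_1\bar a_0$.
\item The remaining maps have vertex set $\ZZ/N_1\sqcup\ZZ/N_2$, with $a_i$ running from $i\in\ZZ/N_1$ to $i\in\ZZ/N_2$:
\[
\begin{array}{c|cccc}
 & (N_1,N_2) & d & w & \la\\ \hline
E_5 & (3,2) & 9 & a_0\bar a_4a_1 & \theta\\
E_7 & (5,4) & 15 & a_0\bar a_8a_3 & 1.107\ldots\\
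E_8 & (5,4) & 16 & a_1\bar a_5a_0 & 1.082\ldots\\
E_{11} & (7,4) & 21 & a_0\bar a_8a_1 & 1.064\ldots
\end{array}
\]
\end{itemize}
The rose and triangle examples are due to \cite{AKR}, and $T_{3,1}$ represents $\psi$. We believe that the stretch factor of $E_4$ also occurs among the examples in \cite{Hil}, and we claim no novelty for that map.

\begin{lem}\label{l:examples}
The maps $R_r$, $T_{r,1}$, $T_{r,2}$ with $r$ odd, $E_4$, $E_7$, and $E_8$ are tt maps representing fully irreducible outer automorphisms.
\end{lem}

\begin{proof}
We begin with the turns taken by $w$. For $R_r$, $E_7$, and $E_8$, the map $Df$ has one cycle among the $a_i$ and one among the $\bar a_i$. On each family it adds $1$ to the index, modulo the length of the cycle.
\begin{itemize}
\item For $R_r$ the cycles have coprime lengths $r$ and $r-1$, and $w$ takes $\{\bar a_0,a_1\}$.
\item For $E_7$ the lengths are $15$ and $12$, and $w$ takes $\{a_3,a_8\}$ and $\{\bar a_0,\bar a_8\}$.
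\item For $E_8$ the lengths are $15$ and $16$, and $w$ takes $\{a_0,a_5\}$ and $\{\bar a_1,\bar a_5\}$.
\end{itemize}
For $T_{r,j}$, and for $E_4$ with $j=2$, there is a single cycle, of length $2d-j$. Give $a_i$ the position $i$ and $\bar a_i$ the position $d-j+i$ modulo $2d-j$, so that $Df$ adds $1$ to positions.
\begin{itemize}
\item For $T_{r,j}$ the directions of the turn taken by $w$ differ in position by $d-2j$. Since $\gcd(d,j)=1$, we have $\gcd(d-2j,2d-j)=3$.
\item For $E_4$ the directions of both turns differ in position by $4$ modulo $12$.
\end{itemize}
In every case these turns are legal, so $f$ is a tt map. Their images join the periodic directions into exactly as many connected sets as there are vertices. The nonperiodic directions are iterates of one end of $a_0$, and $w$ takes a turn between that end and a periodic direction. Hence all local Whitehead graphs are connected.

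The characteristic polynomials of these maps on cellular $1$-chains are
\[t^r-t-1,\quad t^d+t^j+1,\quad t^7+t^2+t+1,\quad t^{15}+t^8-t^3-1,\quad t^{16}+t^5-t-1.\]
Each is the product of the characteristic polynomials on $H_1$ and on reduced $0$-chains. Roots on the unit circle are simple, since the degree exceeds the sum of the other exponents. Three unit complex numbers with sum zero form an equilateral triangle, and four cancel in pairs. It follows that the first polynomial has no root on the unit circle. For the second, such a root has $t^3=1\ne t$; for the third, $t^4=1\ne t$; and for the last two, $t^4=1$ or $t^5=1$. All these numbers are eigenvalues on reduced $0$-chains, so none is an eigenvalue on $H_1$. Proposition~\ref{p:FIC} now applies.
\end{proof}

\section{Reduction to one or two stacks}\label{s:stacks}

Throughout this section, $f\colon\G\to\G$ is an expanding irreducible tt map of rank $r$ with stretch factor $\la$. Put $m=r-1$. Let $\mP$ be the set of periodic vertices, and let $V=|\mP|$, so that $V\leq2m$.

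\subsection{The transition digraph}
A set $S$ of nodes of a digraph is a \emph{feedback set} if it meets every directed cycle. A \emph{return path} is a directed path of positive length with both ends, and no interior node, in $S$. For $u,v\in S$, let $Q_S(u,v)$ be the number of return paths from $u$ to $v$. This number is finite.

\begin{lem}\label{l:digraph}
Suppose $\la^m<2$. Then the transition digraph has either a feedback set with one element, or a feedback set $S=\{a,b\}$ such that $Q_S$ has positive entries and $Q_S(b,a)=Q_S(b,b)=1$.
\end{lem}

\begin{proof}
For a feedback set $S$ and a positive vector $x$ indexed by $S$, put
\[\Pi(S,x)=\prod_{u\in S}\max\{1,(Q_Sx)_u/x_u\}.\]
If $S$ consists of all nodes and $x=\ell$, then $\Pi\leq\la^{3m}<8$. Choose a smallest $S$ for which $\Pi(S,x)<8$ for some $x$. Write $Q=Q_S$, and suppose $|S|\geq2$. We regard the return paths as the arcs of a strongly connected digraph on $S$.

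Whenever $\Pi(S,x)<8$, we have $(Qx)_u>x_u$ for all $u$. Indeed, if $(Qx)_u\leq x_u$, there is no loop at $u$. Then $S'=S-\{u\}$ is a feedback set, and
\[(Q_{S'}x)_v=(Qx)_v-Q(v,u)\bigl(x_u-(Qx)_u\bigr)\leq(Qx)_v\]
for $v\in S'$, contrary to minimality. Also, at least two arcs leave each $u$. For if the only one ended at $v$, then lowering $x_v$ to $x_u$ would not increase $\Pi$ and would make $(Qx)_u=x_u$.

By strong connectivity, $\Pi(S,x)$ bounds every ratio $x_v/x_u$. So we may choose $x$ minimizing $\Pi(S,\cdot)$. Differentiating $\log\Pi$ there shows that the matrix $Q(u,v)x_v/(Qx)_u$ is doubly stochastic. By Birkhoff's theorem, every arc belongs to a \emph{matching}, that is, a set of arcs with one leaving and one entering each node. If two matchings use different outgoing arcs at $t$ nodes, the AM--GM inequality gives $\prod_u(Qx)_u\geq2^t\prod_ux_u$. Thus $t\leq2$.

Suppose $|S|\geq3$, and fix a matching. Every other matching arises from it by switching along disjoint alternating cycles. So the outgoing arc at any given node is changed by some single switch, and each switch changes at most two nodes. If every switch changes just one node, we can perform three at once, giving $t=3$. Otherwise, take a switch changing two nodes $u,v$ and a switch changing a third node. The two resulting matchings differ at all three nodes. Both cases are impossible, so $S=\{a,b\}$.

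If there is no loop at one of $a,b$, the other alone is a feedback set. Otherwise all entries of $Q$ are positive, and the Cauchy--Schwarz inequality gives
\[8>\Pi\geq\Bigl(\sqrt{Q(a,a)Q(b,b)}+\sqrt{Q(a,b)Q(b,a)}\Bigr)^2.\]
So at most one entry exceeds $1$, and one row is $(1,1)$.
\end{proof}

\subsection{The groupoid of periodic vertices}
Let $\mG=\pi_1(\G,\mP)$ be the groupoid of homotopy classes of paths with endpoints in $\mP$. The map $f$ induces an automorphism $F$ of $\mG$. For an oriented edge $e$ and $i\in\ZZ$, define
\[e_i=F^{i-K}[f^K(e)]\in\mG,\]
where $K$ is so large that $f^K$ sends every vertex into $\mP$. This does not depend on $K$, and $F(e_i)=e_{i+1}$. We call the sequence $(e_i)$, or any shift of it, a \emph{stack}. We call $i$ the \emph{index} of the letters $e_i^{\pm1}$.

\begin{lem}\label{l:presentation}
The groupoid $\mG$ is presented by the generators $e_i$ and the relations $e_{i+1}=e^1_i\cdots e^k_i$, where $i\in\ZZ$ and $f(e)=e^1\cdots e^k$.
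\end{lem}

\begin{proof}
Let $\mathcal H$ be the groupoid on $\mP$ with this presentation. The relations hold in $\mG$, so there is a natural map $\mathcal H\to\mG$. The assignment $e\mapsto e_i$ defines a map $\kappa_i$ from homotopy classes of edge paths to $\mathcal H$, and $\kappa_{i+1}=\kappa_i\circ f$. The composition of $\kappa_0|_{\mG}$ with $\mathcal H\to\mG$ is the identity. Also $\kappa_0|_\mG$ is onto, because the generator $e_i$ of $\mathcal H$ equals $\kappa_{i-K}[f^K(e)]=\kappa_0(F^{i-K}[f^K(e)])$.
\end{proof}

For $g\in\mG$ let $\|g\|=\lim_K\la^{-K}\ell(F^Kg)$, where lengths are measured after tightening. The sequence is nonincreasing, so the limit exists. This function is subadditive, and $\|Fg\|=\la\|g\|$. Since $f$ is a tt map, $\|e_i\|=\la^i\ell(e)$.

Call a word in the letters $e_i^{\pm1}$ \emph{legal} if its norm is the sum of the norms of its letters. The right sides of the relations in Lemma~\ref{l:presentation} are legal. Legal words are reduced, and their subwords, inverses, and shifts are legal. Replacing a letter by a legal word equal to it preserves legality.

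\begin{lem}\label{l:onerel}
Suppose $\mG$ is presented by one stack $(b_i)$ and the shifts of a relation $b_d=w$, where $w$ is a reduced word in $b_0,\dots,b_{d-1}$ that involves $b_0$. Then $b_0,\dots,b_{d-1}$ freely generate $\mG$, we have $d=m+V$, and exactly one letter of $w$ has index $0$.
\end{lem}

\begin{proof}
Let $\mF_i$ be the free groupoid on $b_i,\dots,b_{i+d-1}$ with object set $\mP$. The relations give maps $\mF_{i+1}\to\mF_i$, whose direct limit as $i\to-\infty$ is $\mG$.

In the free group on $b_0,\dots,b_{d-1}$, let $H=\langle b_1,\dots,b_{d-1}\rangle$. Write $w=hw'h'$, where $h,h'\in H$ and $w'$ begins and ends with a letter of index $0$. Every nonzero power of $w'$, once reduced, also begins and ends with such a letter. Hence $\langle H,w\rangle=H*\langle w'\rangle$, and this group contains $b_0$ only if $w'$ is a single letter.

The maps $\mF_{i+1}\to\mF_i$ are therefore injective. Since $\mG$ is finitely generated, $\mF_i=\mG$ for some $i$. Applying powers of $F$ shows that this holds for all $i$. The equality $\mF_0=\mG$ gives $d-V=m$, and $b_0\in\mF_1$ shows that $w'$ is a single letter.
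\end{proof}

\subsection{The two normal forms}

\begin{prop}\label{p:normal}
Suppose $\la^m<2$, and put $d=m+V$. Then one of the following holds.
\begin{enumerate}
\item[(I)] There is a stack $(a_i)$ such that $a_0,\dots,a_{d-1}$ freely generate $\mG$, and $a_d=w$ for a legal word $w$ in these generators.
\item[(II)] There are stacks $(a_i)$ and $(b_i)$, positive integers $L,M$ with $L+M=d$, and a sign $\eps$, such that $b_0,\dots,b_{d-1}$ freely generate $\mG$ and
\[b_M=b_0^{\eps}a_0,\qquad a_L=w,\]
with both right sides legal. The word $w$ consists of $p\geq1$ letters $a_l^{\pm1}$ with $0\leq l<L$ and $q\geq1$ letters $b_j^{\pm1}$ with $0\leq j<d$. It has no subword $(b_i^\eps a_i)^{\pm1}$. If $\eps=1$, then $\G$ has at least $M$ directions based in the orbit of the initial vertex of $b_0$.
\end{enumerate}
In both cases, exactly one letter of $w$ has index $0$.
\end{prop}

\begin{proof}
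Let $S$ be given by Lemma~\ref{l:digraph}. The complement of $S$ contains no cycle, so we can successively eliminate the stacks of the edges outside $S$ from the presentation in Lemma~\ref{l:presentation}. For each $a\in S$ there remain the shifts of one relation, which expresses $a_0$ as a legal word. This word has one letter $c_{-t}^{\pm1}$ for each return path of length $t$ from $a$ to $c$. If $|S|=1$, we shift the relation so that its least index is $0$, and Lemma~\ref{l:onerel} gives (I).

Let $S=\{a,b\}$. After reversing edges and shifting the stack of $a$, the relations are $b_M=b_0^\eps a_0$ and $a_0=w$. Here $M$ is the length of the return path from $b$ to $b$, which is a simple cycle. If $\eps=1$, this cycle gives a $Df$-orbit of $M$ distinct directions containing $b$. The $a$-letters of $w$ have negative index. Its $b$-letters have index less than $M$, since $\|a_0\|<\|b_M\|$.

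Replace each subword $(b_i^\eps a_i)^{\pm1}$ of $w$ by $b_{i+M}^{\pm1}$, and repeat while possible. If no $a$-letter survives, eliminating $(a_i)$ leaves the legal relation $b_M=b_0^\eps w$, and we get (I) as before. Otherwise, shift the second relation to $a_L=w$ so that the least index in $w$ is $0$.

Now eliminate $(a_i)$ by means of $a_i=b_i^{-\eps}b_{i+M}$. The remaining relation is $b_{L+M}=b_L^\eps w$. Before the substitution its right side is legal and, as $l<L$, has no subword $(b_i^\eps a_i)^{\pm1}$. It has no subword $(a_i\bar b_{i+M})^{\pm1}$ either, since that word is not legal. So the substitution creates cancellation only when $\eps=1$, and only within maximal subwords
\[(a_la_{l+M}\cdots a_{l+(t-1)M})^{\pm1}=(\bar b_lb_{l+tM})^{\pm1}.\]
The outer letters of these subwords survive, and all cancelled letters have positive index. Thus the reduced right side has as many letters of index $0$ as $w$ has, and its indices lie in $[0,L+M)$. Lemma~\ref{l:onerel} gives (II).
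\end{proof}

In either case one stack generates the connected groupoid $\mG$, which leaves two possibilities for $\mP$.
\begin{itemize}
\item \emph{One orbit.} Here $\mP=\ZZ/N$, and the $i$th generator runs from $i$ to $i+s$, with $\gcd(s,N)=1$. The exponent sum of any closed word in the generators is divisible by $N$.
\item \emph{Two orbits.} Here $\mP=\ZZ/N_1\sqcup\ZZ/N_2$ with $\gcd(N_1,N_2)=1$, and the $i$th generator runs from $i\in\ZZ/N_1$ to $i\in\ZZ/N_2$. The signs of the letters in any word in the generators alternate.
\end{itemize}

In case (I), $F$ is induced by a one-stack map, and taking norms gives \eqref{e:PF}. In case (II), put $X=\la^M$. Let $A=\sum\la^l$ and $B=\sum\la^j$, the sums running over the $a$-letters and the $b$-letters of $w$, respectively. Taking norms gives $\|a_0\|=(X-1)\|b_0\|$ and then $\la^L=A+B/(X-1)$. Hence
\begin{equation}\label{e:two}
\la^d=AX+\frac{BX}{X-1}=A+B+A(X-1)+\frac B{X-1}\geq\bigl(\sqrt A+\sqrt B\bigr)^2.
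\end{equation}

\section{Train track maps with small stretch factor}\label{s:class}

We keep the notation of \S\ref{s:stacks}, and assume throughout this section that $r\geq4$ and $\la^r\leq\la+1$. Then
\begin{equation}\label{e:basic}
\la^m\leq1+\la^{-1}<2,\qquad \la^V<4,\qquad\la^d\leq\la^{3m}<8,\qquad \la^d\leq\la^{V-1}(1+\la).
\end{equation}
Also $\la\leq\rho_r$, where $\rho_r$ is the positive root of $x^r-x-1$. The sequence $\rho_r$ decreases, and
\[\rho_4<1.221,\quad\rho_5<1.168,\quad\rho_6<1.135,\quad\rho_8<1.097,\quad\rho_{10}<1.076,\quad\rho_{16}<1.046.\]
From $\la^{m+1/2}\leq\la^{1/2}+\la^{-1/2}$ we obtain
\begin{equation}\label{e:log}
(m+\tfrac12)\log\la<0.6982,\qquad\text{and}\qquad(m+\tfrac12)\log\la<0.6952\ \text{ if }r\geq6.
\end{equation}
We will repeatedly use that $u^2/(u-1)\geq4$ for $u>1$.

\subsection{Two stacks}

\begin{lem}\label{l:twostacks}
Case \textup{(II)} of Proposition~\ref{p:normal} does not occur.
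\end{lem}

\begin{proof}
Suppose it does. By \eqref{e:two} we have $(\sqrt p+\sqrt q)^2<8$, so $(p,q)$ is one of $(1,1)$, $(2,1)$, $(3,1)$, $(1,3)$, $(1,2)$. Since only one letter of $w$ has index $0$,
\[\la^d\geq(1+\sqrt\la)^2>(1+\la)^2/\la\geq\la^{2m+1}.\]
Thus $V\geq m+2\geq5$. Let $\sigma$ be the exponent sum of the closed word $\bar a_Lw$ when it is written in the $b_i$. Then $\sigma\equiv q\pmod2$ and $|\sigma|\leq2+2p+q$.

\smallskip
\emph{Step 1: $q$ is not odd.} Suppose it is. Then $\sigma$ is odd, so there is one orbit and $N=V$ is an odd divisor of $\sigma$.

If $p+q=4$, then $7.46<\la^d\leq(1+\la^{-1})^3$, so $\la<1.05$. Since $N\leq9$, \eqref{e:basic} gives $\la^d<4$, a contradiction.

If $(p,q)=(2,1)$, then $\la^d>5.82$ and $N\in\{5,7\}$. If $N=7$, then $r\geq5$. For both values of $N$, \eqref{e:basic} gives $\la^d<5.6$, a contradiction.

If $(p,q)=(1,1)$, then $N=|\sigma|=5$. So $r=4$, $d=8$, $\eps=-1$, and $w$ is $\bar a_l\bar b_j$ or $\bar b_j\bar a_l$. Here $b_i$ runs from $i$ to $i+M$, and $a_i$ runs from $i$ to $i+2M$. Matching endpoints gives
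\[(j,l)\equiv(3+M,\,3+2M)\quad\text{or}\quad(j,l)\equiv(3+3M,\,3+M)\pmod5.\]
One of $j,l$ is $0$, and $(\la^{j/2}+\la^{l/2})^2\leq\la^8\leq(1+\la)^2$ shows that the other is at most $2$. The congruences then force $(j,l)=(0,2)$ and $M\equiv2$ or $4$. Consequently $\la^4=1+\la$ and equality holds in \eqref{e:two}. This means that $X=1+\la^{-1}=\la^3$, so $M=3$, a contradiction.

\smallskip
\emph{Step 2: estimates for $(p,q)=(1,2)$.} Let $l$ be the index of the $a$-letter of $w$, and let $j,j'$ be the indices of its $b$-letters. By \eqref{e:two} and weighted AM--GM,
\[\la^d\geq\bigl(\la^{l/2}+\sqrt2\,\la^{(j+j')/4}\bigr)^2\geq(1+\sqrt2)^2\la^{0.41l+0.29(j+j')}.\]
Together with \eqref{e:log} and $d=m+V$, this gives
\begin{equation}\label{e:V}
2m\geq V>1.52m+1.26+0.41l+0.29(j+j').
\end{equation}
Two of $l,j,j'$ are positive, so $m\geq4$ and $V\geq8$.

We have $l<m$. Otherwise \eqref{e:two} gives $\la^{3m/2}\geq\la^{m/2}+\sqrt2$, which is false when $\la^m<2$. We also have $j,j'<V$. Otherwise $B\geq1+\la^V>1+\la^d/2>3.9$, and \eqref{e:two} gives $\la^d>8$.

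\smallskip
\emph{Step 3: one orbit.} Here $|\sigma|\leq6<N$, so $\sigma=0$. Thus the two $b$-letters have opposite signs, and if $\eps=-1$ the $a$-letter is positive. The indices $l,j,j'$ lie in $[0,N)$, so any two that are congruent modulo $N$ are equal. As $w$ is reduced, its $b$-letters are therefore not adjacent. So $w=b_ja_l^{\pm1}\bar b_{j'}$ or $w=\bar b_ja_l^{\pm1}b_{j'}$.

Suppose $\eps=1$. Then $N\mid M$, and $d<2N$ gives $M=N$ and $L=m$. Each $a_i$ is a loop at the terminal vertex of $b_i$. The first form of $w$ forces $j=l=j'$, although exactly one index is $0$. The second forces $j=L$, so that the legal word $b_Lw$ is not reduced.

Suppose $\eps=-1$. The first form forces $j\equiv L$ and $l\equiv j+M\equiv m\pmod N$, contrary to $l<m$. The second forces $j=l$, so that $w$ contains the excluded subword $\bar b_la_l$.

\smallskip
\emph{Step 4: two orbits.} Here $\eps=1$ and $N_1\mid M$, and $a_i$ runs from $i$ to $i+M$ in $\ZZ/N_2$. So $w$ is a product of $a_l^{\pm1}$ and $\bar b_jb_{j'}$ in some order, and $s=|j-j'|$ is a positive multiple of $N_1$. Comparing the endpoints of $a_L$ and $w$ shows that $N_2$, and hence $N_1N_2$, divides one of $s$, $2M+s$, $2M-s$. If $s=2M$, then \eqref{e:two} gives $\la^d>X(1+X^2)/(X-1)\geq8$. So all three numbers are nonzero, and
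\[N_1N_2\leq2M+s.\]
The sum of $(\text{valence}-2)$ over the vertices of $\G$ is $2m$. The first orbit carries at least $M$ directions, so $2m\geq M-2N_1+N_2$. Eliminating $M$ gives
\begin{equation}\label{e:product}
(N_1+2)(N_2-4)\leq4m+s-8.
\end{equation}

Either $l\geq1$ or $j+j'\geq s+2$. So \eqref{e:V} gives $2m\geq V>1.52m+1.67+0.29s$. It follows that
\[m>3.47+0.6s\qquad\text{and}\qquad N_2\geq V-s>6.9+0.2s>7.\]
The two factors in \eqref{e:product} are thus at least $3$, and their sum is $V-2$. So their product is at least $3(V-5)>4.56m+0.87s-9.99$. Now \eqref{e:product} gives $m<3.56+0.24s$. As $s\geq1$, this contradicts $m>3.47+0.6s$.
\end{proof}

\subsection{One stack \& one vertex orbit}
We are now in case (I). Let $k\geq2$ be the length of $w$. We may replace every $a_i$ by $\bar a_i$, which reverses the order of the letters of $w$. We will use the following observation:
\begin{equation}\label{e:illegal}
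\text{if $w$ begins with $a_x$ and $|y-z|=d-x$, then $\bar a_ya_z$ is not legal.}
\end{equation}
Indeed, if $z>y$, say, then $a_z$ equals a shift of $w$ that begins with $a_y$.

\begin{lem}\label{l:oneorbit}
If $\mP$ is one orbit, then $F$ is induced by a rose map, by $T_{r,j}$ with $j\in\{1,2,4\}$, or by $E_4$.
\end{lem}

\begin{proof}
If $N=1$, then $d=r$. Since $\la^r\leq\la+1$, equation \eqref{e:PF} shows that $w$ has just two letters, with indices $0$ and $1$. This is a rose map.

Let $N\geq2$, and let $\sigma$ be the exponent sum of the cyclically reduced closed word $\bar a_dw$. Read this word as a walk on $\ZZ$, moving right at positive letters and left at negative ones. The index of a letter modulo $N$ is determined by the unit interval it crosses, and any $N$ consecutive intervals give all residues.

\smallskip
\emph{Suppose $\sigma=0$.} Then $k+1\geq4$, and the cyclic word has two disjoint pairs of adjacent letters of opposite sign. Extend these to a pairing of all letters in which paired letters cross the same interval in opposite directions. The partner of $\bar a_d$ is $a_{d-\alpha N}$ for some $\alpha\geq1$. One of the two adjacent pairs does not contain $\bar a_d$, and its indices differ by $\beta N$ for some $\beta\geq1$. Put $Y=\la^N<4$.

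If $\alpha\geq2$, then $N\leq m$, so $Y<2$. Then $\la^mY=\la^d\geq2+Y>2Y$, contrary to $\la^m<2$. So $\alpha=1$, and \eqref{e:PF} gives
\[2(Y-1)>\la^d-\la^{d-N}\geq1+Y^\beta+(k-3).\]
Thus $k<2Y-Y^\beta$, which forces $\beta=1$ and $k=3$. After reversal, $w$ is $a_{d-N}\bar a_ya_z$ or $a_{d-N}a_y\bar a_z$, with $|y-z|=N$. The first contradicts \eqref{e:illegal}. In the second, replace $a_y$ and $a_z$ by the corresponding shifts of $w$. The result contains $\bar a_{y+z-d}\,a_{2z-d}$, which again contradicts \eqref{e:illegal}.

\smallskip
\emph{Suppose $\sigma\neq0$.} Since $N\mid\sigma$, every residue modulo $N$ occurs among the indices of $\bar a_dw$. So $\la^d\geq1+\la+\dots+\la^{N-2}$, and \eqref{e:basic} gives
\[\la^{-1}+\dots+\la^{-(N-1)}\leq1+\la.\]
This fails if $N\geq5$, and it fails if $N=4$ and $r\geq5$. For $2\leq N\leq4$ we have $k\leq\la^d\leq\la^{N-1}(1+\la)<N+1$. Since $k+1\geq|\sigma|\geq N$ and $k+1\equiv\sigma\pmod2$, it follows that $k+1=|\sigma|=N$. Hence $N\in\{3,4\}$, and all letters of $w$ are negative.

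If $N=3$, then after reversal $w=\bar a_j\bar a_0$, and matching endpoints shows that the map is $T_{r,j}$. By \eqref{e:basic}, $1+\la^j\leq\la^2+\la^3<1+\la^5$. So $j\in\{1,2,4\}$.

If $N=4$, then $r=4$ and $d=7$. After reversal, the indices of $w$ are congruent to $2,1,0$ modulo $4$, in that order, and the last is $0$. An index of $5$ or more would give $\la^7\geq2+\la^5>\la^3+\la^4$, contrary to \eqref{e:basic}. So the map is $E_4$.
\end{proof}

\subsection{One stack \& two vertex orbits}
Reverse the stack if necessary so that $N_1\geq N_2$, and put $Y=\la^{N_1}$. By coprimality, $N_1>N_2$ unless both equal $1$. The word $w$ consists of a letter $a_x$ followed by one or more pairs $\bar a_ya_z$. We have $d-x=\alpha N_1$ with $\alpha\geq1$, and in each pair $z-y$ is a nonzero multiple of $N_1$. Comparing terminal vertices gives
\begin{equation}\label{e:cong}
\alpha\equiv\sum_{\text{pairs}}(z-y)/N_1\pmod{N_2}.
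\end{equation}
Put $Z=\la^d/Y$. By \eqref{e:basic},
\begin{equation}\label{e:Z}
Z\leq\la^{N_2-1}(1+\la).
\end{equation}

\begin{lem}\label{l:three}
The word $w$ has length $3$.
\end{lem}

\begin{proof}
Suppose there are at least two pairs. If $\alpha\leq2$, then $\la^d(1-Y^{-2})\geq2(1+Y)$, so $\la^d\geq2Y^2/(Y-1)\geq8$. Hence $\alpha\geq3$. From $3+2Y\leq\la^d=\la^m\la^V<2Y^2$ we get $Y>1.82$. Since $Y^\alpha\leq\la^d<8$, we have $\alpha=3$ and $Y<2$.

If there were a third pair, or a pair with $|z-y|\geq2N_1$, we would have $\la^d\geq2+3Y>2Y^2$. So \eqref{e:cong} reads $3\equiv\pm1\pm1$, and $N_2\in\{1,3,5\}$. Now $Z\geq2+3/Y>3.5$, so \eqref{e:Z} gives $\la^{N_2-1}>1.57$. As $\rho_4^2<1.5$, we must have $N_2=5$. But then $N_1\geq6$ and $r=d-N_1-4\geq8$, whereas $\rho_8^4<1.5$.
\end{proof}

\begin{lem}\label{l:twoorbits}
If $\mP$ consists of two orbits, then the conclusion of Theorem~\ref{t:class} holds.
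\end{lem}

\begin{proof}
By Lemma~\ref{l:three}, $w=a_x\bar a_ya_z$. Write $z-y=\gamma N_1$, $\beta=|\gamma|$, and $j=\min\{y,z\}$. Exactly one of $x,j$ is zero. We have
\begin{equation}\label{e:three}
\la^d=\la^x+\la^j(1+Y^\beta),\qquad r=(\alpha-1)N_1+x-N_2+1,
\end{equation}
as well as $\alpha\equiv\gamma$ and $x\equiv y$ modulo $N_2$. By \eqref{e:illegal}, $\beta\neq\alpha$. If $\beta\geq2\alpha$, then with $u=Y^\alpha$ we get $\la^d\geq u(1+u^2)/(u-1)\geq8$. So $\beta<2\alpha$, and therefore $\alpha\geq2$.

\smallskip
\emph{Case 1: $\alpha=2$.} Suppose $\beta=3$. Then
\[Z\geq\frac{Y(1+Y^3)}{Y^2-1}\geq\frac{Y^2}{Y-1}\geq4.\]
Here $N_2\in\{1,5\}$, and if $N_2=5$, then $d>3N_1$ gives $r>8$. Both possibilities contradict \eqref{e:Z}.

So $\beta=1$ and $N_2\in\{1,3\}$. Put $c_i=\bar a_ia_{i+N_1}$. Then $a_0,\dots,a_{N_1-1},c_0,\dots,c_{d-N_1-1}$ is a free basis of $\mG$, and in the corresponding graph the vertices of the first orbit are leaves. Hence $c_0,\dots,c_{d-N_1-1}$ freely generate the full subgroupoid on the second orbit. We have $F(c_i)=c_{i+1}$ and
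\[c_{d-N_1}=\bar c_xc_j^{\gamma}.\]
Thus the same outer automorphism is represented by a one-stack map with $N_2$ vertices and a word of length $2$. By \eqref{e:three}, $\la^x(Y^2-1)=\la^j(1+Y)$, so $\la^{d-N_1}=\la^x+\la^j$. Hence $\la$ is the PF eigenvalue of this map. Exactly as for $N=1$ and $N=3$ in Lemma~\ref{l:oneorbit}, it is a rose map or one of $T_{r,1},T_{r,2},T_{r,4}$.

\smallskip
\emph{Case 2: $\alpha\geq3$ and $N_2=1$.} Here $Y^2\leq Z\leq1+\la$, so $Y<1.5$. Then $Z\geq1+2/Y>2.3$, contrary to \eqref{e:Z}.

\smallskip
\emph{Case 3: $\alpha\geq3$, $N_2\geq2$, and $r\leq5$.} By \eqref{e:three}, $r\geq N_2+3$. So $r=5$ and $(\alpha,N_1,N_2,x)=(3,3,2,0)$. Then $\la^9\geq1+\la+\la^4$, that is, $(\la^4+1)(\la^5-\la-1)\geq0$. Equality must hold, so $\{y,z\}=\{1,4\}$. Since $y$ is even, the map is $E_5$.

\smallskip
\emph{Case 4: $\alpha\geq3$, $N_2\geq2$, and $r\geq6$.} By AM--GM, $\la^{d-(x+y+z)/3}\geq3$. So \eqref{e:log} gives $3d-(x+y+z)>4.74(m+\frac12)$. Substituting $d=\alpha N_1+x$ and $m=d-N_1-N_2$ turns this into
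\begin{equation}\label{e:linear}
4.74N_2>cN_1+2.74x+2j+2.37,\qquad\text{where } c=1.74\alpha+\beta-4.74.
\end{equation}
As $N_1\geq N_2+1$ and $x+j\geq1$, it follows that $(4.74-c)N_2>c+4.37$. In particular $c<4.74$, so $(\alpha,\beta)$ is $(3,1)$, $(3,2)$, $(3,4)$, $(4,1)$, or $(4,2)$. Since $N_2$ divides $\alpha\pm\beta$, the same inequality leaves only
\[(\alpha,\beta,N_2)\in\{(3,1,2),\ (4,1,5),\ (3,2,5),\ (3,1,4)\}.\]
For $(3,1,2)$, inequality \eqref{e:linear} forces $N_1=3$ and $x=0$, so $r=5$, which is excluded here. In the other three cases $\gamma=-\beta$, so
\[z=j,\qquad y=z+\beta N_1\equiv x\pmod{N_2}.\]

For $(4,1,5)$, inequality \eqref{e:linear} forces $(N_1,x,z)=(6,0,1)$, which violates this congruence.

For $(3,2,5)$ we have $Z\geq Y+2/Y>2.82$, so \eqref{e:Z} gives $r\leq9$. Then $N_1=6$ and $x\leq1$. The congruence and $y<d$ leave only $(d,x,y,z)=(18,0,15,3)$, with $r=8$. This requires $\la^{15}(\la^3-1)=1+\la^3$, which is impossible since $\la^3<1.33$.

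For $(3,1,4)$, the number $N_1\geq5$ is odd, $x\equiv z+N_1\pmod4$, and $1.48N_1+2.74x+2z<16.59$. The solutions are
\[(N_1,x,z)=(5,0,3),\quad(5,1,0),\quad(7,0,1),\quad(9,1,0).\]
The first three are $E_7$, $E_8$, and $E_{11}$. The last has $r=16$ and $V=13$, so \eqref{e:basic} requires $1+\la+\la^9\leq\la^{12}+\la^{13}$. This is false for $1<\la\leq1.046$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
By \eqref{e:basic}, Proposition~\ref{p:normal} applies. Lemma~\ref{l:twostacks} excludes case (II). In case (I), the conclusion follows from \eqref{e:PF} and Lemmas~\ref{l:oneorbit} and~\ref{l:twoorbits}.
\end{proof}

\section{Minimal stretch factors of irreducible elements}\label{s:minimal}

\begin{proof}[Proof of Theorem~\ref{t:minimal}]
By Lemma~\ref{l:examples}, the six listed values are attained by the fully irreducible elements represented by $T_{r,1}$, $T_{r,2}$, $E_4$, $E_7$, $E_8$, and $R_r$, respectively. The first five are less than $\rho_r$, and the last equals $\rho_r$.

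For $r=2$, stretch factors are spectral radii of matrices in $\mathrm{GL}_2(\ZZ)$, and the least one greater than $1$ is $\rho_2$. For $r=3$, the assertions are proved in \cite{AHLP} and \cite{Hil}.

Let $r\geq4$, and let $\vphi$ be irreducible of infinite order with $\la(\vphi)\leq\rho_r$. Then $\vphi$ appears in the list of Theorem~\ref{t:class}. All rose maps have PF eigenvalue $\rho_r$. The other candidates are as follows.
\begin{itemize}
\item If $r\equiv0\pmod3$, they are $T_{r,1}$ and $T_{r,4}$. The first has the smaller eigenvalue.
\item If $r\equiv1\pmod3$, they are $E_4$ in rank $4$ and $E_7$ in rank $7$.
\item If $r\equiv5\pmod6$, they are $T_{r,2}$, together with $E_5$ and $E_{11}$ in their ranks. The eigenvalues $1.123\ldots$ of $T_{5,2}$ and $1.059\ldots$ of $T_{11,2}$ are smaller than those of $E_5$ and $E_{11}$.
\item If $r\equiv2\pmod6$, they are $T_{r,2}$, together with $E_8$ in rank $8$. Here $T_{r,2}$ interchanges the subgraph of even edges and the subgraph of odd edges. These subgraphs are noncontractible and share no edge, so $T_{r,2}$ represents a reducible element and is excluded.
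\end{itemize}
This gives the stated minima, and their uniqueness in the first five cases. Finally $\la_r\to1$, so the defining equations give $\la_r^{\,r}\to2$.
\end{proof}

\section{Minimal stretch factors of arbitrary elements}\label{s:all}

Suppose $\mF$ is a maximal proper $\vphi$-invariant free factor system. By \cite[Theorem 8.24]{FM}, $\vphi$ is represented by a tt map on a graph of groups with trivial edge groups, whose nontrivial vertex groups represent $\mF$. This map sends vertices to vertices, stretches every edge by one factor $\la\geq1$, and is irreducible if $\la>1$. The \emph{free} vertices, meaning those with trivial group, have valence at least $3$. Translation length in the Bass--Serre tree is bounded by a multiple of word length, so $\la(\vphi)\geq\la$.

\begin{lem}\label{l:relative}
If $\mF$ is nonempty and $\la>1$, then $\la^{r-1}>7/4$.
\end{lem}

\begin{proof}
Put $m=r-1$, and suppose $\la^m\leq7/4$. Let $r_v$ be the rank of the group at the vertex $v$. Then $m=\sum_v(\frac12\operatorname{valence}(v)-1+r_v)$, and each term is at least $\frac12$. So there are again at most $2m$ vertices and $3m$ edges. Every nonfree vertex is periodic. Let $N$ be the number of free periodic vertices.

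We repeat \S\ref{s:stacks} for the fundamental groupoid of the graph of groups. Presentations are now relative to the vertex groups. Words may contain vertex group elements, which have norm zero and do not count as letters. Two adjacent letters can cancel only if the element between them is trivial.

Lemmas~\ref{l:digraph} and~\ref{l:presentation} hold with the same proofs. In Lemma~\ref{l:onerel} we add the vertex groups to $H$, and to the ambient group, as free factors. Both groups remain free, so the argument is the same, and the Euler characteristic count becomes
\[d=m+V-\sum_vr_v\leq m+N.\]
In Proposition~\ref{p:normal} we absorb vertex group elements into $a_0$, so that the first relation reads $b_M=gb_0^\eps a_0$ with $g$ in a vertex group. We replace a subword $(b_i^\eps a_i)^{\pm1}$ only when the element between its two letters is trivial. Nontrivial elements can only prevent cancellations, so again no letter of index $0$ cancels. We obtain case (I) or case (II) with the above value of $d$, and \eqref{e:PF} or \eqref{e:two} holds accordingly.

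In either case $\la^d\geq2$, so $N>0$. Hence $\mP$ consists of two orbits, one of which is the set of free periodic vertices. In case (II), having two orbits forces $q$ to be even. Then \eqref{e:two} gives $\la^d>5.82>(7/4)^3$, contrary to $d\leq3m$.

So we are in case (I). Orient the stack to start at the free orbit, and put $Y=\la^N\leq(7/4)^2$. The word $w$ begins with $a_{d-\alpha N}$ for some $\alpha\geq1$. Its next two letters meet at a free vertex, so their indices differ by a nonzero multiple of $N$. If $\alpha=1$, then $\la^m\geq\la^{d-N}\geq(Y+1)/(Y-1)>1.9$. If $\alpha\geq2$, then $Y\leq\la^{d-N}\leq7/4$, and so $\la^m\geq\la^{d-N}\geq1+2/Y>2$. Both are contradictions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
Write the asserted minimum as $\theta^{1/g(r)}$. Thus $g(r)=\lfloor r/3\rfloor$, except that $g(2)=0.321\ldots$ and $g(5)=1.326\ldots$. For $r\in\{2,5\}$ this value is attained by Theorem~\ref{t:minimal}. For other $r$, write $F_r$ as the free product of $g(r)$ copies of $F_3$ and a free group of rank at most $2$. Permute the copies cyclically with first return map $\psi$, and fix the last factor. The resulting element has stretch factor $\theta^{1/g(r)}$.

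The function $g$ is nondecreasing, and $kg(s)\leq g(ks)$ for $k\geq1$ and $s\geq2$. This is clear unless $s\in\{2,5\}$ and $k\geq2$. In that case $g(s)<(s-1)/3$, so $kg(s)<(ks-2)/3\leq g(ks)$.

We prove the lower bound by induction on $r$. The case $r=2$ was noted in \S\ref{s:minimal}. Let $r\geq3$ and $\la(\vphi)>1$, and choose a maximal proper invariant free factor system $\mF$.

If $\mF$ is empty, then $\la(\vphi)\geq\la_r$, and it suffices to check that $\la_r\geq\theta^{1/g(r)}$. For $r\in\{3,4,5,7,8\}$ this follows from the values in Theorem~\ref{t:minimal} and $\theta^{1/2}<1.081$. For the other ranks, the defining polynomials give $\la_r^{r+3/2}>2>\theta^{4.4}$, and $r+\frac32\leq4.4\lfloor r/3\rfloor$.

Next suppose that some factor in $\mF$ has an exponentially growing first return map. Let $s$ be its rank and $k$ its period. Then $2\leq s<r$ and $ks\leq r$, so by induction
\[\la(\vphi)\geq\theta^{1/(kg(s))}\geq\theta^{1/g(r)}.\]

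In the remaining case $\mF$ is nonempty and all the first return maps grow polynomially, since growth is always either exponential or polynomial \cite{BH}. The factor $\la$ of the relative tt map then exceeds $1$. For otherwise the map would permute the edges of the graph of groups, and $\vphi$ would grow polynomially. Lemma~\ref{l:relative} gives $\la(\vphi)^{r-1}>7/4>\theta^{3.5}$. Since $r-1\leq3.5\,g(r)$ for all $r\geq3$, the proof is complete.
\end{proof}

\begin{thebibliography}{AHLP}

\bibitem[AKR]{AKR} Y. Algom-Kfir and K. Rafi, \emph{Mapping tori of small dilatation expanding train-track maps}, Topology Appl. \textbf{180} (2015); arXiv:1209.5635.

\bibitem[AHLP]{AHLP} N. Andrew, P. Hillen, R. A. Lyman, and C. E. Pfaff, \emph{Low complexity among principal fully irreducible elements of $\mathrm{Out}(F_3)$}, arXiv:2405.03681.

\bibitem[BH]{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. (2) \textbf{135} (1992), 1--51.

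\bibitem[Bro]{Bro} K. S. Brown, \emph{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. \textbf{90} (1987), 479--504.

\bibitem[FM]{FM} S. Francaviglia and A. Martino, \emph{Stretching factors, metrics and train tracks for free products}, Illinois J. Math. \textbf{59} (2015); arXiv:1312.4172.

\bibitem[Hil]{Hil} P. Hillen, \emph{Latent symmetry of graphs and stretch factors in $\mathrm{Out}(F_r)$}, arXiv:2409.19446.

\bibitem[Hir]{Hir} E. Hironaka, \emph{Small dilatation pseudo-Anosov mapping classes and short circuits on train track automata}, arXiv:1403.2987.

\bibitem[Kap]{Kap} I. Kapovich, \emph{Detecting fully irreducible automorphisms: a polynomial time algorithm}, with an appendix by M. C. Bell, Exp. Math. \textbf{28} (2019); arXiv:1609.03820.

\bibitem[McM]{McM} C. T. McMullen, \emph{Entropy and the clique polynomial}, J. Topol. \textbf{8} (2015), 184--212.

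\end{thebibliography}

\end{document}
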